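\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tn}[1]{{|\!|\!|#1|\!|\!|}}

\begin{document}

\title[Diffusion with random point interactions]{Kinetic limit and diffusion for the Schr\"odinger equation with random point interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We place point interactions of arbitrary strength $\alpha\in\R$ at the points of a Poisson process of small density $\rho$ in $\R^3$. We prove that the Schr\"odinger flow is governed by the linear Boltzmann equation, with the exact cross section of one centre, up to times $\rho^{-1-\kappa}$ for some $\kappa>0$. The convergence holds in probability, and not only on average.

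In particular, after the mean free time the ballistic spreading of a wave packet gives way to diffusion, with an explicit diffusion constant. The proof rests on Krein's formula for the addition of one centre and uses no perturbation series.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about a quantum particle in $\R^3$ scattered by infinitely many point interactions, placed at random with a small positive density.

The Hamiltonian is often written as $-\Delta+\mu\sum_{y\in Y}\delta_y$. In three dimensions this sum has no meaning, and the interaction must be encoded in a boundary condition \cite{AGHH}. Let $Y\subset\R^3$ be locally finite and let $\alpha\in\R$. The domain of $H=H_Y$ consists of the functions $u\in L^2(\R^3)\cap H^2_{loc}(\R^3\setminus Y)$ whose Laplacian on $\R^3\setminus Y$ is square integrable and which satisfy
\begin{equation}\label{bc}
u(x)=q_y\Big(\frac1{4\pi|x-y|}+\alpha\Big)+o(1),\qquad x\to y,\quad y\in Y,
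\end{equation}
for some numbers $q_y$, called the charges of $u$. In the sense of distributions,
\begin{equation}\label{action}
Hu=-\Delta u-\sum_{y\in Y}q_y\delta_y .
\end{equation}
We study $\psi(t)=e^{-itH}f$.

For finite $Y$, D'Ancona, Pierfelice and Teta \cite{DPT} proved, under a spectral assumption, that
\begin{equation}\label{disp}
\|w^{-1}e^{-itH}P_{ac}f\|_{L^\infty}\le C|t|^{-3/2}\|wf\|_{L^1},
\end{equation}
where the weight $w$ compensates for the singularities in \eqref{bc}. Unweighted estimates and $L^p$ bounds for the wave operators were obtained in \cite{IS,DMSY}. Infinite short range arrays on the line are treated in \cite{DDL}. In all these situations the particle escapes from the scatterers and spreads like a free one.

A gas of centres of density $\rho$ should behave differently. Multiple scattering theory, which goes back to Foldy \cite{Fo}, predicts a linear Boltzmann equation at times of order $\rho^{-1}$, and diffusion afterwards.

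Most rigorous results of this kind concern weak potentials. In that regime the Boltzmann equation was derived by Spohn \cite{Sp} and by Erd\H os and Yau \cite{EY}, with self-averaging due to Chen \cite{Ch}. Diffusion beyond the kinetic time was proved by Erd\H os, Salmhofer and Yau \cite{ESY}, and by other methods in \cite{He,BDH}. At low density, Eng and Erd\H os \cite{EE} derived the Boltzmann equation for the averaged state, at times of order $\rho^{-1}$, for smooth scatterers so small that their Born series converges; see also \cite{Mi}. For random point interactions, the regime in which the gas acts as an effective potential was studied in \cite{FHT}. We know of no earlier derivation of the Boltzmann equation for a random gas of point interactions, and of no earlier proof of diffusion in the low density limit.

To state the result, put $P=-i\nabla$ and $\hat f(k)=\int e^{-ik\cdot x}f(x)\,dx$. The cross section of one centre and the corresponding collision rate are
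\[
\sigma(k)=\frac{4\pi}{(4\pi\alpha)^2+|k|^2},\qquad \nu(k)=2|k|\sigma(k).
\]
For $\|f\|_{L^2}=1$, let $(X_T,K_T)$ be the following random flight. At time zero $X_0=0$, and $K_0$ has law $\mu_f=(2\pi)^{-3}|\hat f(k)|^2dk$. The position moves with velocity $2K_T$. At rate $\nu(K_T)$ the momentum jumps to a uniformly distributed point of the sphere on which it lies. The law of the flight solves the linear Boltzmann equation
\[
\partial_TF+2k\cdot\nabla_XF=\nu(k)(\Pi F-F),
\]
where $\Pi$ is the average over the direction of $k$. We write $\mathbf E$ for expectation with respect to the flight.

From now on $Y$ is a Poisson process of intensity $\rho$ in $\R^3$, and $\E$ is the expectation with respect to $Y$.

\begin{theorem}\label{th1}
Let $\alpha\in\R$, $L>0$ and $\hat f,a\in C_0^\infty(\R^3\setminus\{0\})$, with $\|f\|_{L^2}=1$. There is a constant $C$ such that, for all $0<\rho\le1$, $t\ge0$ and $|\zeta|\le L$,
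\begin{equation}\label{main}
\E\Big|\langle\psi(t),e^{i\rho\zeta\cdot x}a(P)\psi(t)\rangle-\mathbf E\big[e^{i\zeta\cdot X_{\rho t}}a(K_{\rho t})\big]\Big|\le C\rho^{1/336}(1+\rho t)^{10}.
\end{equation}
\end{theorem}

The error stays small during a number of collisions which is a positive power of $1/\rho$. This gives two limit theorems.

\begin{theorem}\label{th2}
Let $\alpha\in\R$, let $f\in L^2(\R^3)$ have norm one, and let $\phi$ be continuous with compact support. The following limits hold in $L^1(\mathbb P)$ as $\rho\to0$.

(i) For every $T\ge0$ and every bounded continuous $a$,
\[
\langle\psi(T/\rho),\phi(\rho x)a(P)\psi(T/\rho)\rangle\to\mathbf E[\phi(X_T)a(K_T)].
\]

(ii) If $t=t(\rho)$ satisfies $\rho t\to\infty$ and $t\le\rho^{-1-\kappa}$, with $\kappa=1/4000$, then
\[
\int\phi\Big(\frac{x}{\sqrt{t/\rho}}\Big)|\psi(t,x)|^2dx\to\iint\phi(X)\frac{e^{-|X|^2/4\mathcal D(k)}}{(4\pi\mathcal D(k))^{3/2}}\,dX\,\mu_f(dk),
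\]
where
\[
\mathcal D(k)=\frac{2|k|}{3\sigma(k)}=\frac{|k|\,((4\pi\alpha)^2+|k|^2)}{6\pi}.
\]
\end{theorem}

No spectral assumption is made. The resonant case $\alpha=0$ and the attractive case $\alpha<0$ are included, and the centres may come arbitrarily close to each other.

\begin{remark}
By (ii), the mass stays at distance of order $t/\sqrt{\rho t}\ll t$ from the origin. Thus the free rate in \eqref{disp} cannot hold in the gas uniformly in $\rho$. The exponents in our theorems are not optimized. The datum $f$ is independent of $\rho$, as in \cite{ESY}, so the semiclassical wave packets of \cite{EE} are not covered. We prove nothing about the limit $t\to\infty$ at fixed $\rho$.
\end{remark}

The proof computes the collision term by adding one centre to the gas. This is the rank one method of random matrix theory \cite{MP}. It requires a local law: seen from the new centre, the resolvent of the gas must be close to the free one, at distances $\eta\ll\rho$ from the spectrum. The idea of deriving such a law from concentration of measure, with an a priori $L^p$ bound inherited from the free Laplacian, is taken from the work of Black, Drogin and Hern\'andez \cite{BDH} on the Anderson model.

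Here the perturbation is singular and is not small in norm, and clusters of centres give heavy tails to the resolvent. We therefore measure the perturbation in a trace norm per unit volume, and we control the tails by positivity after an integration in the energy.

Section 2 collects the properties of $H_Y$ that we need. Section 3 contains the local law. Theorems \ref{th1} and \ref{th2} are proved in Sections 4 and 5.

\section{The Schr\"odinger operator with random point interactions}

Constants $C$ never depend on $\rho$, $t$ or $\eta$. We may assume that $\rho$ is small. The norm of $L^2(\R^3)$ is denoted by $\|\cdot\|$, and the scalar product is antilinear in the first entry.

Kaminaga, Mine and Nakano \cite{KMN} proved that $H_Y$ is self-adjoint whenever, for some $r>0$, all connected components of the $r$-neighbourhood of $Y$ are bounded, and that a Poisson configuration has this property almost surely. The property survives the addition or removal of a point.

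Let $z=E+i\eta$ with $\eta>0$, and let $R=R_Y(z)=(H_Y-z)^{-1}$. For $y\notin Y$, functions in the domain are $H^2$ near $y$. Hence $(Rg)(y)=\int R(y,x)g(x)\,dx$ with $R(y,\cdot)\in L^2$. The kernel is symmetric. The function $R\delta_y=R(\cdot,y)$ satisfies \eqref{bc} and solves $(-\Delta-z)u=\delta_y$ outside $Y$. We set
\[
m(y)=\lim_{x\to y}\Big(R(x,y)-\frac1{4\pi|x-y|}\Big),\qquad \tau(y)=\frac1{\alpha-m(y)}.
\]
When $y$ is omitted, it is understood that $y=0$. A subscript $0$ refers to $Y=\emptyset$, so that $H_0=-\Delta$ and $m_0=i\sqrt z/4\pi$. The resolvent identity shows that $m$ and $\tau$ are holomorphic in $z$ and that
\begin{equation}\label{ward}
\Im m(y)=\eta\|R\delta_y\|^2>0,\qquad \Im\tau(y)=|\tau(y)|^2\,\Im m(y).
\end{equation}
Krein's formula for the addition of a centre is
\begin{equation}\label{krein}
R_{Y\cup\{y\}}\,g=Rg+\tau(y)(Rg)(y)\,R\delta_y .
\end{equation}
Indeed, the right hand side solves the equation and satisfies \eqref{bc} on $Y\cup\{y\}$. Its charge at $y$ is $\tau(y)(Rg)(y)$. The formula also holds for $g=\delta_0$.

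Let $d=\min(1,\operatorname{dist}(0,Y))$. Choose a bump function $u$ at scale $d$, supported in $\{|x|<d\}$, with $u(0)=1$. For bounded $z$,
\[
1=\int R(0,x)(-\Delta-z)u\,dx\le Cd^{-1/2}\|R\delta_0\|.
\]
Since $\mathbb P(d<r)\le C\rho r^3$ for $r\le1$, we conclude that
\begin{equation}\label{crude}
|\tau|\le\frac1{\Im m}\le\frac C{\eta d},\qquad \E[d^{-1}1_{d<1}]\le C\rho,\qquad \E|\tau|\le\frac C\eta .
\end{equation}

We next describe how stationarity is used. A \emph{stationary kernel} is a measurable function $Q_Y(y,x)$ such that $Q_{Y+h}(y+h,x+h)=e^{i\xi\cdot h}Q_Y(y,x)$ for all $h$ and some fixed $\xi$. A uniformly bounded random operator $B$ obeying the same rule is called \emph{covariant}. Bounded functions of $H$ or of $P$, multiplication by $e^{i\xi\cdot x}$, and their products, adjoints and complex conjugates are covariant.

Since $|Q(0,x)|$ and $|Q(-x,0)|$ have the same law, we can define
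\[
\tn Q^2=\E\|Q(0,\cdot)\|^2=\E\|Q(\cdot,0)\|^2 .
\]
For example, $\tn R^2=\E\,\Im m/\eta$. Using one or the other expression, we see that $\tn{QB}$ and $\tn{BQ}$ are at most $\|B\|\,\tn Q$. By the spectral theorem, if $Q$ does not depend on $E$,
\begin{equation}\label{sumrule}
\int_\R\tn{QR}^2dE=\int_\R\tn{RQ}^2dE=\frac\pi\eta\tn Q^2 .
\end{equation}
For $\varphi\in L^2$, the variable $|(Q\varphi)(y)|$ has the same law as $|\int Q(0,x)\varphi(x+y)\,dx|$. Plancherel's theorem gives
\begin{equation}\label{tr}
\E\|Q\varphi\|^2\le\|\hat\varphi\|_\infty^2\,\tn Q^2 ,
\end{equation}
which is also true for $\varphi=\delta_0$. In particular, for a stationary field $\omega(y)\ge0$,
\begin{equation}\label{transport}
\E\int\omega(y)|(RB\varphi)(y)|^2dy\le\eta^{-1}\|B\|^2\|\hat\varphi\|_\infty^2\,\E[\omega(0)\,\Im m].
\end{equation}
Here $B=1$ when $\varphi=\delta_0$.

We need two facts on the Poisson process \cite[Chapters 4 and 20]{LP}. The first is Mecke's formula
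\[
\E\sum_{y\in Y}F(y,Y)=\rho\int\E F(y,Y\cup\{y\})\,dy .
\]
For the second, put $D_yZ=Z(Y\cup\{y\})-Z(Y)$. Give the points independent uniform arrival times in $[0,1]$, and let $\mathcal F_s$ be generated by the points which arrive before $s$. For real square integrable functions $Z,W$ of $Y$,
\begin{equation}\label{cov}
\operatorname{Cov}(Z,W)=\rho\int_0^1\!\!\int\E\big[\E(D_yZ|\mathcal F_s)\,\E(D_yW|\mathcal F_s)\big]dy\,ds .
\end{equation}
Let $\mathcal N$ denote the norm of $L^1+L^2$ for the measure $\rho\,dy\,d\mathbb P$. It is monotone in the modulus of the function.

\begin{lemma}\label{poinc}
If $Z$ is integrable, then $\E|Z-\E Z|\le4\,\mathcal N(D_yZ)$.
\end{lemma}

\begin{proof}
Let $Z$ be real and bounded, and take $W=\operatorname{sign}(Z-\E Z)$. The function $\E(D_yW|\mathcal F_s)$ is bounded by $2$. By \eqref{cov}, its squared norm in $L^2(\rho\,dy\,ds\,d\mathbb P)$ is $\operatorname{Var}W\le1$. Thus \eqref{cov} gives $\E|Z-\E Z|\le2\mathcal N(D_yZ)$. Truncation does not increase $|D_yZ|$, so the general case follows by truncating the real and imaginary parts.
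\end{proof}

Fix a large ball in momentum space. Let $\mathcal T$ consist of $\delta_0$ and of all $\varphi$ such that $\hat\varphi$ is supported in this ball and $\|\hat\varphi\|_{C^3}\le1$. For $\varphi,\varphi'\in\mathcal T$ we write
\[
R[\varphi,\varphi']=\int\varphi\,R\varphi'\,dx,\qquad\text{with the convention } R[\delta_0,\delta_0]=m .
\]
By \eqref{krein},
\begin{equation}\label{diff}
D_yR[\varphi,\varphi']=\tau(y)(R\varphi)(y)(R\varphi')(y).
\end{equation}
The free quantity $R_0[\varphi,\varphi']$ is either $m_0$ or the Cauchy transform of a density which is $C^3$ on $(0,\infty)$. It is therefore $C^2$ up to the real axis near any compact subset of $(0,\infty)$, uniformly in $\varphi,\varphi'$.

We also use the Helffer--Sj\"ostrand formula
\[
F(H)=\frac1\pi\int_{\mathbb C}\bar\partial\tilde F(z)(H-z)^{-1}d^2z .
\]
Here $\tilde F$ is an extension of $F\in C^{n+1}_0(\R)$, supported in $\operatorname{supp}F+i[-1,1]$, with $|\bar\partial\tilde F|\le C\|F\|_{C^{n+1}}|\Im z|^n$.

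\begin{lemma}\label{first}
Let $I$ be a bounded interval, $0<\eta\le2$ and $\varphi,\varphi'\in\mathcal T$. Then
\begin{align}
&\E|R[\varphi,\varphi']-R_0[\varphi,\varphi']|\le C\rho\eta^{-3/2}\qquad(E\in I),\label{a}\\
&\int_I\E\big(\Im m+\Im\tau+|\tau|^{1/2}\big)dE\le C,\label{b}\\
&\int_I\tn{R-R_0}^2dE\le C\rho\eta^{-2},\label{c}\\
&\tn{F(H)-F(H_0)}\le C\rho^{1/2}\|F\|_{C^2}\qquad(F\in C^2_0(I)).\label{d}
\end{align}
\end{lemma}

\begin{proof}
Let $q_y$ be the charges of $R\varphi'$. By Mecke's formula, \eqref{krein}, \eqref{transport} and \eqref{ward},
\[
\E\sum_{y\in Y}|q_y|^2=\rho\,\E\int|\tau(y)(R\varphi')(y)|^2dy\le\frac\rho\eta\,\E\,\Im\tau<\infty .
\]
So $\sum q_y\delta_y$ is tempered, and \eqref{action} gives $(R-R_0)\varphi'=\sum q_yR_0\delta_y$. For $g\in L^2$ or $g=\delta_0$ we obtain
\begin{equation}\label{series}
\int g\,(R-R_0)\varphi'\,dx=\sum_{y\in Y}q_y(R_0g)(y).
\end{equation}
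The series converges absolutely almost surely. Indeed, Mecke's formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{series2}
\E\sum_{y\in Y}|q_y(R_0g)(y)|\le\rho\,\|R_0g\|\,(\eta^{-1}\E\,\Im\tau)^{1/2}.
\end{equation}
For $g\in\mathcal T$ we have $\|R_0g\|\le\|R_0\delta_0\|\le C\eta^{-1/2}$. Together with \eqref{crude}, this proves \eqref{a}.

In particular $\E|m|+\E|\tau|\le C$ at $z=i$. A positive harmonic function $h$ on the upper half plane satisfies $\int_Ih(E+i\eta)\,dE\le Ch(i)$, by the Poisson representation and Harnack's inequality. Applying this to $\Im m$, to $\Im\tau$ and to $\Re(\tau/i)^{1/2}\ge|\tau/2|^{1/2}$, we get \eqref{b}.

Next, \eqref{ward} gives
\[
\tn{R-R_0}^2=\eta^{-1}\E\,\Im(m-m_0)-2\Re\,\E\langle R_0\delta_0,(R-R_0)\delta_0\rangle .
\]
Use \eqref{series2} with $g=\delta_0$ and with $g=\overline{R_0\delta_0}$. Both terms are at most $C\rho\eta^{-2}(\E\,\Im\tau)^{1/2}$, and \eqref{c} follows from \eqref{b}. Finally, \eqref{d} follows from \eqref{c} and the Helffer--Sj\"ostrand formula with $n=1$; the lower half plane is treated by taking adjoints.
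\end{proof}

\section{Proof of the local law}

Lemma \ref{first} compares $R$ with $R_0$ only for $\eta\gg\rho$, that is, before the first collision. We now go below this scale. In this section $I$ is any compact interval in $(0,\infty)$, and
\[
0<\eta\le\rho,\qquad \lambda=\frac\rho\eta\ge1,\qquad \varepsilon=\lambda^{5/2}\rho^{1/168}.
\]
We first show that the influence \eqref{diff} of a single centre is small.

\begin{lemma}\label{infl}
Let $\varphi,\varphi'\in\mathcal T$, and let $B$ be covariant with $\|B\|\le1$, with $B=1$ if $\varphi=\delta_0$. Then
\[
\int_I\mathcal N\big(\tau(y)(RB\varphi)(y)(R\varphi')(y)\big)dE\le C\lambda^{5/2}\rho^{1/12}.
\]
\end{lemma}

\begin{proof}
Put $u=R\varphi'$ and $\ell=\rho^{1/12}$. We claim that
\begin{equation}\label{deloc}
\rho\int_I\E\int|u|^21_{|u|>\ell}\,dy\,dE\le C\lambda^4\rho^{1/6}.
\end{equation}
Let $\eta_1=\rho^{5/6}$ and $z_1=E_1+i\eta_1$, with $|E_1-E|\le\eta_1$. Then $|z-z_1|\le2\eta_1$. Write $S=R(z_1)$ and $S_0=R_0(z_1)$. The resolvent identity, used twice, gives $R=Q_1+Q_2$ with
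\begin{align*}
Q_1&=(z-z_1)^2S_0RS_0,\\
Q_2&=S+(z-z_1)S^2+(z-z_1)^2\big[(S-S_0)RS+S_0R(S-S_0)\big].
\end{align*}

The free resolvent satisfies $\|R_0(z)\|_{L^{4/3}\to L^4}\le C|z|^{-1/4}$, by \cite{KRS}. Since $S_0S_0^*=(S_0-S_0^*)/2i\eta_1$, it follows that $\|S_0\|_{L^2\to L^4}\le C\eta_1^{-1/2}$. Also $\|R\|\le\eta^{-1}$ and $\|S_0\varphi'\|\le C\eta_1^{-1/2}$. Hence, for every configuration,
\[
\|Q_1\varphi'\|_{L^4}\le C\eta_1/\eta=C\lambda\rho^{-1/6}.
\]

For the other term,
\[
\tn{Q_2}\le3\tn S+4\eta_1\big(\tn{(S-S_0)R}+\tn{R(S-S_0)}\big).
\]
We average over $E_1$ and integrate over $E$, performing the $E$ integration first by means of \eqref{sumrule}. With $I'$ a slightly larger interval, \eqref{b} and \eqref{c} give
\[
\frac1{2\eta_1}\int_I\int_{|E_1-E|\le\eta_1}\tn{Q_2}^2dE_1dE\le C\int_{I'}\Big(\tn S^2+\frac{\eta_1}\eta\tn{S-S_0}^2\Big)dE_1\le\frac{C\lambda}{\eta_1}.
\]
For each $E_1$ we have the pointwise bound
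\[
|u|^21_{|u|>\ell}\le4|Q_2\varphi'|^2+16\ell^{-2}|Q_1\varphi'|^4 .
\]
By \eqref{tr}, the left hand side of \eqref{deloc} is thus at most $C\lambda\rho/\eta_1+C\rho\ell^{-2}\lambda^4\rho^{-2/3}$. This proves the claim.

By \eqref{transport}, \eqref{ward} and \eqref{b},
\[
\rho\int_I\E\int|\tau(y)(RB\varphi)(y)|^2dy\,dE\le C\lambda .
\]
Split the product in the statement according to whether $|u|>\ell$ or not. The first part has $L^1$ norm, integrated over $I$, at most $C\lambda^{1/2}\cdot\lambda^2\rho^{1/12}$. The second part has $L^2$ norm, integrated over $I$, at most $C\lambda^{1/2}\ell$.
\end{proof}

\begin{proposition}[Local law]\label{local}
For $\varphi,\varphi'\in\mathcal T$,
\[
\int_I\E\big|R[\varphi,\varphi']-R_0[\varphi,\varphi']\big|\,dE\le C\varepsilon .
\]
\end{proposition}

\begin{proof}
By \eqref{diff} and Lemmas \ref{poinc} and \ref{infl},
\begin{equation}\label{conc}
\int_I\E\big|R[\varphi,\varphi']-\E R[\varphi,\varphi']\big|\,dE\le C\lambda^{5/2}\rho^{1/12}.
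\end{equation}
It remains to identify the mean. The operator $\E R$ is convolution with $G(x)=\E R(x,0)$. By \eqref{action}, \eqref{krein} and Mecke's formula,
\[
(-\Delta-z)G=\delta_0+\rho\,\E[\tau(x)R(x,0)].
\]
Let $N=\rho^{-1/42}$. Let $\tau_*$ be any number with $\Im\tau_*\ge0$ and $|\tau_*|\le N$, and put $z_*=z+\rho\tau_*$. Then
\[
G=R_0(z_*)\delta_0+\rho R_0(z_*)e,\qquad e(x)=\E[(\tau(x)-\tau_*)R(x,0)].
\]
By stationarity $e(x)=\E[(\tau-\tau_*)R(0,-x)]$, so that
\[
\|e\|\le\eta^{-1/2}\,\E\big[|\tau-\tau_*|(\Im m)^{1/2}\big].
\]
Moreover $\|R_0(z_*)\delta_0\|\le C\eta^{-1/2}$, because $\Im z_*\ge\eta$. Taking expectations in \eqref{series} shows that $\E m$ is the regular part of $G$ at the origin. Since $R_0[\varphi,\varphi']$ is Lipschitz in $z$, we obtain for all $\varphi,\varphi'\in\mathcal T$
\begin{equation}\label{mean}
\big|\E R[\varphi,\varphi']-R_0[\varphi,\varphi']\big|\le C\rho N+C\lambda\,\E\big[|\tau-\tau_*|(\Im m)^{1/2}\big].
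\end{equation}

Let $m',\tau'$ be computed from an independent copy of $Y$. We take $\tau_*=\tau'1_{|\tau'|\le N}$ in \eqref{mean}, and integrate over the copy and over $E\in I$. On the set where $|\tau|,|\tau'|\le N$,
\[
|\tau-\tau_*|^2\le2N|\tau||\tau'||m-m'|\le2N^3|m-m'|.
\]
By the Cauchy--Schwarz inequality, \eqref{b} and \eqref{conc}, this set contributes at most $C(N^3\lambda^{5/2}\rho^{1/12})^{1/2}$ to the integral of $|\tau-\tau_*|(\Im m)^{1/2}$.

The complementary set has measure at most $CN^{-1/2}$, by \eqref{b}. On it $|\tau_*|\le|\tau|$, so that $|\tau-\tau_*|(\Im m)^{1/2}\le2(\Im\tau)^{1/2}$. Its contribution is at most $CN^{-1/4}$, again by \eqref{b}. With our choice of $N$, both contributions are at most $C\lambda^{5/4}\rho^{1/168}$, and the proof is complete.
\end{proof}

The collision term contains $\tau$, which is large when $m$ is close to $\alpha$. The next lemma shows that such events carry little weight.

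\begin{lemma}\label{tails}
Let $\varphi\in\mathcal T\cap L^2$ and $g=R[\varphi,\delta_0]$. Then
\[
\int_I\E\Big[\big(|\tau-\tau_0|^2+|\tau g-\tau_0g_0|^2\big)\Im m\Big]dE\le C\varepsilon .
\]
The free quantities $\tau_0,g_0$ may be evaluated either at $E+i\eta$ or at $E+i0$.
\end{lemma}

\begin{proof}
The two choices differ by $O(\eta)$, so by \eqref{b} it is enough to treat the first. Put
\[
h=\langle\varphi,R\varphi\rangle,\qquad \Phi=\langle\varphi,R_{Y\cup\{0\}}\varphi\rangle=h+\tau g\,R[\bar\varphi,\delta_0].
\]
These functions are holomorphic in $z$, have nonnegative imaginary part, and are bounded by $C/\Im z$. By \eqref{krein} and \eqref{ward},
\begin{equation}\label{gtau}
|\tau g|^2\,\Im m=\eta\|(R_{Y\cup\{0\}}-R)\varphi\|^2\le2\Im\Phi+2\Im h .
\end{equation}
Choose $0\le\beta\in C_0^\infty(I')$ equal to $1$ on $I$, where $I'\subset(0,\infty)$ is a compact interval. Let $\Delta(z)$ be the sum of $|R[\varphi_1,\varphi_2]-R_0[\varphi_1,\varphi_2]|$ over $\varphi_1,\varphi_2\in\{\delta_0,\varphi,\bar\varphi\}$. Fix $c>0$ such that $\Im m_0\ge2c$ for $\Re z\in I'$.

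Suppose that $\Re z\in I'$, $0<\Im z\le2$ and $\Delta\le c$. Then $m$ and $\tau$ are bounded, and $\tau$, $\tau g$, $\Phi$ differ from their values for $Y=\emptyset$ by at most $C\Delta$.

Let $\Psi$ be either $\tau$ or $\Phi$. By \eqref{a}, both $\E\Delta$ and $\mathbb P(\Delta>c)$ are at most $C\rho(\Im z)^{-3/2}$. On the event $\Delta>c$ we use \eqref{crude} and $|\Phi|\le C/\Im z$. This gives
\[
\E|\Psi-\Psi_0|\le C\rho(\Im z)^{-5/2}.
\]
The function $\E(\Psi-\Psi_0)$ is holomorphic. Stokes' formula, with an extension of $\beta$ such that $|\bar\partial\tilde\beta(E+is)|\le Cs^3$, therefore yields
\begin{equation}\label{stokes}
\Big|\int\beta(E)\,\E(\Psi-\Psi_0)(E+i\eta)\,dE\Big|\le C\rho\int_0^1s^3(s+\eta)^{-5/2}ds\le C\rho .
\end{equation}

We now work on the line $\Im z=\eta$, with the measure $\beta(E)\,dE\,d\mathbb P$. By Proposition \ref{local}, $\int\Delta\le C\varepsilon$. Hence the set $\mathcal B=\{\Delta>c\}$ has measure at most $C\varepsilon$, and $\int_{\mathcal B}(\Im m+\Im h)\le C\varepsilon$. Furthermore, by \eqref{stokes},
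\[
\int_{\mathcal B}\Im\Psi=\int\Im(\Psi-\Psi_0)-\int_{\mathcal B^c}\Im(\Psi-\Psi_0)+\int_{\mathcal B}\Im\Psi_0\le C\varepsilon .
\]
Outside $\mathcal B$, the integrand in the statement is at most $C\Delta$. On $\mathcal B$ it is at most $C(\Im\tau+\Im\Phi+\Im h+\Im m)$, by \eqref{ward} and \eqref{gtau}. The lemma follows.
\end{proof}

\section{Proof of Theorem \ref{th1}}

Fix $t\ge0$ and put
\[
\eta=\min(\rho,1/t),\qquad\xi=\rho\zeta,\qquad A_b=e^{i\xi\cdot x}b(P).
\]
Then $\lambda=\max(1,\rho t)$. We may assume $\varepsilon\le1$, since otherwise \eqref{main} is trivial.

Choose closed annuli $\mathbb A\subset\operatorname{int}\mathbb A'$, centred at the origin and not containing it, such that $\mathbb A$ contains the supports of $\hat f$ and $a$. Choose real functions $\chi,\chi_1\in C_0^\infty(0,\infty)$ such that $\chi(|k|^2)=1$ on $\mathbb A'$ and $\chi_1=1$ on $\operatorname{supp}\chi$. Let $I$ contain $\operatorname{supp}\chi_1$, and let the ball defining $\mathcal T$ contain a neighbourhood of $\mathbb A'$.

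\subsection*{Step 1. Localization in energy}
Let $\theta(s)=(2\pi)^{-1}\int e^{-isE}\chi(E)\,dE$, and define
\[
U(E)=\chi(E)R(E+i\eta)f,\qquad v(s)=\frac1{2\pi i}\int e^{-isE}U(E)\,dE .
\]
Equivalently, $v(s)=\int_0^\infty\theta(s-s')e^{-\eta s'}\psi(s')\,ds'$. Then $v(s)$ belongs to the domain of $H$, both $\|v\|$ and $\|\dot v\|$ are bounded, and
\begin{equation}\label{veq}
\dot v=-iHv-\eta v+\theta f,\qquad \int_\R\|v(s)\|^2ds\le C/\eta .
\end{equation}
Put $t_0=\rho^{-1/8}$. We have
\[
e^{\eta s}v(s)=\int_{-\infty}^s\theta(s')e^{\eta s'}e^{is'H}ds'\,\psi(s),\qquad \int_\R\theta(s')e^{is'H}ds'=\chi(H).
\]
Since $\theta$ is a Schwartz function, it follows that
\begin{equation}\label{comp1}
\|e^{\eta s}v(s)-\chi(H)\psi(s)\|\le C(\eta+s^{-1})\le C\rho^{1/8},\qquad t_0\le s\le1/\eta .
\end{equation}
Recall that $\chi(H_0)f=f$. Applying \eqref{d} and \eqref{tr} to $F=\chi$ and to $F=\chi(E)e^{-isE}$, we get
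\begin{equation}\label{comp2}
\E\|\chi(H)\psi(s)-\psi(s)\|^2\le C\rho,\qquad \E\|\chi(H)\psi(s)-e^{-isH_0}f\|^2\le C\rho(1+s)^4
\end{equation}
for all $s\ge0$.

\subsection*{Step 2. The wave seen by one centre}
Let $v^y$ be the function $v$ for the configuration $Y\cup\{y\}$. Let $q(s,y)$ be the charge of $v^y(s)$ at $y$. For $b\in C^3$ supported in our ball, put $p_b(s,y)=(b(P)v^y(s))(y)$. We use the norm
\[
\|q\|_*^2=\rho\,\E\iint|q(s,y)|^2dy\,ds .
\]
By \eqref{veq}, $\|v\|_*\le C\lambda^{1/2}$. Define the multipliers
\[
\mathsf t(k)=\frac{\chi_1(|k|^2)}{\alpha-i|k|/4\pi},\qquad \mathsf g_b(k)=\frac1{(2\pi)^3}\int\frac{b(k')\,dk'}{|k'|^2-|k|^2-i0}.
\]
We claim that
\begin{equation}\label{seen}
\begin{split}
\|q-\mathsf t(P)v\|_*&\le C(\lambda\varepsilon)^{1/2},\\
\|p_b-(b+\mathsf g_b\mathsf t)(P)v\|_*&\le C(\lambda\varepsilon)^{1/2}\|b\|_{C^3}.
\end{split}
\end{equation}

We may assume $\|b\|_{C^3}\le1$. Put $g(y)=(b(P)R\delta_y)(y)$. This field is stationary, and $g(0)=R[\varphi,\delta_0]$ with $\hat\varphi(k)=b(-k)$. By \eqref{krein}, the functions $q$ and $p_b$ are obtained from
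\[
\tau(y)U(E,y)\qquad\text{and}\qquad(b(P)U)(E,y)+\tau(y)g(y)U(E,y)
\]
by the same Fourier integral that gives $v$ from $U$. We use Plancherel's theorem in $s$. By \eqref{transport} and Lemma \ref{tails}, replacing $\tau(y)$ and $\tau(y)g(y)$ by their free values at $E+i0$ produces an error whose squared norm is at most $C\lambda\varepsilon$.

On $\operatorname{supp}\chi$ these free values coincide with $F(E)$, where $F=\chi_1\tau_0$ or $F=\chi_1\tau_0g_0$. In both cases $\|F\|_{C^2}\le C$. We next replace $F(E)$ by $F(H_0)$. The operator $(F(E)-F(H))R$ has norm at most $\|F'\|_\infty$. Hence \eqref{tr}, \eqref{sumrule} and \eqref{d} give
\[
\rho\int_I\E\|(F(E)-F(H_0))Rf\|^2dE\le C\rho+C\frac\rho\eta\tn{F(H)-F(H_0)}^2\le C\lambda\rho .
\]
This proves \eqref{seen}.

\subsection*{Step 3. The kinetic equation}
For $b\in C_0^\infty(\mathbb A')$ put
\[
W(s,b)=\E\langle v(s),A_bv(s)\rangle,\qquad \mathcal Lb=2i\,\xi\cdot k\,b+\rho\nu(\Pi b-b),
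\]
and
\[
r(s,b)=\partial_sW(s,b)+2\eta W(s,b)-W(s,\mathcal Lb).
\]
For fixed $s$, the map $b\mapsto r(s,b)$ is linear and continuous in the supremum norm. We shall prove that
\begin{equation}\label{kin}
\int_{t_0}^\infty|r(s,b)|\,ds\le C\lambda\varepsilon^{1/2}\|b\|_{C^3}.
\end{equation}

Let $\|b\|_{C^3}\le1$. Note that $A_b^*=e^{-i\xi\cdot x}b^\sharp(P)$, where $b^\sharp(k)=\overline{b(k-\xi)}$. By Mecke's formula and \eqref{seen}, for almost every $(s,Y)$ the charges $q_y$ of $v(s)$ are square summable. The same holds for the values of $A_bv(s)$ and $A_b^*v(s)$ on $Y$. These two functions belong to every Sobolev space, so a cutoff argument allows us to use them as test functions in \eqref{action}. From \eqref{veq} we get
\begin{align*}
\Big(\frac d{ds}+2\eta\Big)\langle v,A_bv\rangle={}&\langle v,i[H_0,A_b]v\rangle+O(|\theta(s)|)\\
&-i\sum_{y\in Y}\bar q_y\,(A_bv)(y)+i\sum_{y\in Y}\overline{(A_b^*v)(y)}\,q_y .
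\end{align*}
The commutator is $A_{b'}$ with $b'=i(2\xi\cdot k+|\xi|^2)b$. The term $|\xi|^2b$ contributes at most $C|\xi|^2/\eta\le C\lambda\rho$ to \eqref{kin}. The term containing $\theta$ contributes at most $C/t_0$.

By Mecke's formula, the expectation of the two sums is
\begin{equation}\label{coll}
\rho\,\E\int e^{i\xi\cdot y}\big(-i\,\bar q\,p_b+i\,\overline{p_{b^\sharp}}\,q\big)dy .
\end{equation}
We substitute the approximations \eqref{seen}. By the Cauchy--Schwarz inequality, the error in $L^1(ds)$ is at most $C\lambda\varepsilon^{1/2}$. For bounded Lipschitz multipliers $b_1,b_2$,
\[
\int e^{i\xi\cdot y}\,\overline{b_1(P)v}\;b_2(P)v\,dy=\langle v,A_{\bar b_1b_2}v\rangle+O(|\xi|\,\|v\|^2).
\]
Also, replacing $b^\sharp$ by $\bar b$ changes the multipliers by $O(|\xi|)$. After multiplication by $\rho$ and integration in $s$, these last errors are at most $C\lambda\rho$. Thus, up to an error allowed in \eqref{kin}, the quantity \eqref{coll} equals $\rho W(s,b'')$, where
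\[
b''=-i\bar{\mathsf t}\,(b+\mathsf g_b\mathsf t)+i\big(b+\overline{\mathsf g_{\bar b}}\,\bar{\mathsf t}\big)\mathsf t=-2\,\Im\mathsf t\;b-i|\mathsf t|^2\big(\mathsf g_b-\overline{\mathsf g_{\bar b}}\big).
\]
The principal values cancel in the last bracket:
\[
\mathsf g_b-\overline{\mathsf g_{\bar b}}=\frac{2\pi i}{(2\pi)^3}\int b(k')\,\delta(|k'|^2-|k|^2)\,dk'=\frac{i|k|}{2\pi}\,\Pi b .
\]
Both $b$ and $\Pi b$ are supported in $\mathbb A'$, where
\[
2\,\Im\mathsf t=\frac{|k|}{2\pi}|\mathsf t|^2=\nu .
\]
Hence $b''=\nu(\Pi b-b)$, and \eqref{kin} is proved.

\subsection*{Step 4. The expectation}
Let $a_s=e^{s\mathcal L}a$. This function is supported in $\mathbb A$. Since $\mathcal L$ is the generator of the flight with the phase $e^{i\zeta\cdot X}$ inserted, $e^{s\mathcal L}$ is a contraction in $L^\infty$ and
\begin{equation}\label{fk}
\int a_s\,d\mu_f=\mathbf E\big[e^{i\zeta\cdot X_{\rho s}}a(K_{\rho s})\big].
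\end{equation}
The radial derivative and the generators of rotations commute with $\Pi$. The commutator of a product of $n$ such fields with $\mathcal L$ therefore has norm at most $C\rho$ from $C^{n-1}(\mathbb A')$ to $C^0(\mathbb A')$. Duhamel's formula and induction on $n$ give $\|a_s\|_{C^n}\le C(1+\rho s)^n$.

To use \eqref{kin} with the time dependent symbol $a_s$, we expand it in a Fourier series on a large cube. We then multiply the series by a cutoff in $C_0^\infty(\mathbb A')$ which equals $1$ on $\mathbb A$. This gives, for $0\le s\le t$,
\[
a_s=\sum_{n\in\mathbb Z^3}c_n(s)e_n,\qquad\|e_n\|_{C^3}\le C\langle n\rangle^3,\qquad|c_n(s)|\le C\lambda^7\langle n\rangle^{-7},
\]
with $e_n\in C_0^\infty(\mathbb A')$ independent of $s$.

Suppose that $t\ge t_0$. We have
\[
\frac d{ds}\big[e^{2\eta s}W(s,a_{t-s})\big]=e^{2\eta s}r(s,a_{t-s}),
\]
and $\eta t\le1$. Applying \eqref{kin} to each $e_n$ and summing, we obtain
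\begin{equation}\label{dual}
\big|e^{2\eta t}W(t,a)-e^{2\eta t_0}W(t_0,a_{t-t_0})\big|\le C\lambda^8\varepsilon^{1/2}\le C\lambda^{10}\rho^{1/336}.
\end{equation}
By \eqref{comp1} and \eqref{comp2}, the first term is $\E\langle\psi(t),A_a\psi(t)\rangle+O(\rho^{1/8})$. In the second term we may replace $e^{\eta t_0}v(t_0)$ by $e^{-it_0H_0}f$, with an error of the same size. For $0\le s\le t_0$ and bounded $b$, a Fourier transform gives
\[
\langle e^{-isH_0}f,A_be^{-isH_0}f\rangle=\int b\,d\mu_f+O(\rho t_0\|b\|_\infty).
\]
Finally $\|a_{t-t_0}-a_t\|_\infty\le C\rho t_0$. Hence
\begin{equation}\label{avg}
\Big|\E\langle\psi(t),A_a\psi(t)\rangle-\int a_t\,d\mu_f\Big|\le C\lambda^{10}\rho^{1/336}.
\end{equation}
If $t<t_0$, then \eqref{avg} follows directly from \eqref{comp2}, the free computation above and $\|a_t-a\|_\infty\le C\rho t_0$.

\subsection*{Step 5. The fluctuations}
Let $F(E)=\chi(E)e^{-itE}$, $u=F(H)f$ and $Z=\langle u,A_au\rangle$. By \eqref{comp2},
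\[
\E\big|Z-\langle\psi(t),A_a\psi(t)\rangle\big|\le C\rho^{1/2}.
\]
We have
\begin{align*}
|D_yZ|&\le|\langle A_a^*u,D_yu\rangle|+|\langle A_au,D_yu\rangle|+\|a\|_\infty\|D_yu\|^2,\\
\|D_yu\|^2&=\langle f,(D_y\chi^2(H))f\rangle-2\Re\langle u,D_yu\rangle .
\end{align*}
So $|D_yZ|$ is bounded by a finite sum of terms $C|\langle Bf,(D_yF_1(H))f\rangle|$, where $B$ is covariant and $F_1$ is $F$ or $\chi^2$.

Let $\vartheta\in C_0^\infty(-1,1)$ equal $1$ on $[-1/2,1/2]$. We extend $F_1$ to the plane as
\[
\tilde\chi(z)e^{-itz}\vartheta(\Im z/\eta)\qquad\text{or}\qquad\tilde\chi(z)^2\vartheta(\Im z/\eta),
\]
where $|\bar\partial\tilde\chi|\le C|\Im z|^3$. Since $\eta t\le1$, the extension is supported in $|\Im z|\le\eta$ and satisfies $|\bar\partial\tilde F_1|\le C\eta^{-4}|\Im z|^3$. By the Helffer--Sj\"ostrand formula and \eqref{krein},
\[
\langle Bf,(D_yF_1(H))f\rangle=\frac1\pi\int\bar\partial\tilde F_1(z)\,\tau(y)\,(R\,\overline{Bf})(y)\,(Rf)(y)\,d^2z ,
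\]
where $\tau$ and $R$ are evaluated at $z$. We apply Lemma \ref{infl} on each line $\Im z=s\in(0,\eta]$, and to the complex conjugate when $\Im z<0$. Lemma \ref{poinc} then gives
\[
\E|Z-\E Z|\le4\mathcal N(D_yZ)\le C\int_0^\eta\frac{s^3}{\eta^4}\Big(\frac\rho s\Big)^{5/2}\rho^{1/12}ds\le C\lambda^{5/2}\rho^{1/12}.
\]
Together with \eqref{avg} and \eqref{fk}, this proves \eqref{main}. \qed

\section{Proof of Theorem \ref{th2}}

Both sides of (i) and (ii) are continuous in $f\in L^2$, uniformly in $\rho$, $t$ and $Y$. We may therefore assume that $\hat f\in C_0^\infty(\R^3\setminus\{0\})$. By uniform approximation we may also assume that $\phi$ is a Schwartz function.

In both cases the right hand side of \eqref{main} tends to zero, because $10\kappa<1/336$. Choose a radial $a_*\in C_0^\infty(\R^3\setminus\{0\})$ with $0\le a_*\le1$ and $a_*=1$ on $\operatorname{supp}\hat f$. The flight preserves $|K|$, so Theorem \ref{th1} with $\zeta=0$ gives
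\[
\E\|(1-a_*(P))\psi(t)\|^2\le\E\langle\psi(t),(1-a_*(P))\psi(t)\rangle\to0 .
\]
Thus we may insert the factor $a_*(P)$ in every observable.

For (i), we approximate $aa_*$ uniformly by functions in $C_0^\infty(\R^3\setminus\{0\})$ and write $\phi$ as a Fourier integral. The claim follows from Theorem \ref{th1} and dominated convergence in $\zeta$.

For (ii), we use Theorem \ref{th1} with $a=a_*$ and $\zeta=\zeta'/\sqrt{\rho t}$, which is bounded for each fixed $\zeta'$. The same argument gives, with $T=\rho t$,
\[
\E\Big|\int\phi\Big(\frac x{\sqrt{t/\rho}}\Big)|\psi(t,x)|^2dx-\mathbf E\,\phi\Big(\frac{X_T}{\sqrt T}\Big)\Big|\to0 .
\]
Condition on $K_0=k$. After the first jump, the displacements between consecutive jumps are independent and identically distributed. They are centred, with covariance $8|k|^2/3\nu(k)^2$ times the identity, and their mean duration is $1/\nu(k)$. By the central limit theorem for renewal sums, $X_T/\sqrt T$ converges in law, as $T\to\infty$, to a centred Gaussian with covariance
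\[
\frac{8|k|^2}{3\nu(k)}=2\mathcal D(k)
\]
times the identity. Integration with respect to $\mu_f$ completes the proof. \qed

\end{document}
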